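# The Separable Nullstellensatz is PSPACE-Complete

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that deciding whether a system of polynomial equations over $\mathbb F_q(t)$ has a solution in the separable closure of $\mathbb F_q(t)$ is $\mathsf{PSPACE}$-complete. Over the algebraic closure, the same question lies in the counting hierarchy, by a theorem of Andrews, Garg, and Schost. Our lower bound holds over every imperfect field, and in particular for Hilbert's tenth problem over $\mathbb F_q[[t]]$ and $\mathbb F_q((t))$. We also show that solvability in a prescribed finite field $\mathbb F_{q^N}$, with $N$ in binary, is not in the counting hierarchy unless that hierarchy equals $\mathsf{PSPACE}$. We know of no earlier lower bound beyond $\mathsf{NP}$-hardness for any of these problems.

## 1 Introduction

### 1.1 Background

Whether a system of polynomial equations can be solved depends on where one looks for the solution, and so does the cost of finding out. Over the integers the question is undecidable [Mat70], and the same holds over $\mathbb F_q(t)$ [Phe91, Vid94]. Over a fixed finite field it is $\mathsf{NP}$-complete. Between these extremes lie the classical infinite fields for which an algorithm exists, such as the complex, real, and $p$-adic numbers. Here the exact complexity has been hard to determine.

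Over an algebraically closed field, the problem is known as Hilbert's Nullstellensatz. Degree bounds [Kol88] and parallel linear algebra place it in $\mathsf{PSPACE}$. Koiran [Koi96] proved that over $\mathbb C$ it lies in $\mathsf{AM}$, assuming the Generalized Riemann Hypothesis. Andrews, Garg, and Schost [AGS26] lowered the $\mathsf{PSPACE}$ bound to the counting hierarchy $\mathsf{CH}$ in every characteristic, including for coefficients in $\mathbb F_q(t_1,\dots,t_\ell)$. Their result was soon followed by $\mathsf{CH}$ bounds for the existential theory of the reals [Mei26, Ope26], for approximate satisfiability [BSTW26], and for further geometric problems [AGOS26].

Throughout this progress, the lower bound for solvability stayed at $\mathsf{NP}$-hardness. It is therefore natural to ask whether solving equations is ever harder than that over a classical decidable field, and whether $\mathsf{CH}$ suffices for all such fields. Positive characteristic, which [AGS26] singles out as poorly understood, is the place to look.

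A field $K$ of characteristic $p$ has two closures. Inside the algebraic closure sits the separable closure $K^{\mathrm{sep}}$, which is the one seen by Galois theory. A variety has a point in $K^{\mathrm{sep}}$ exactly when it contains a nonempty subvariety that is smooth over $K$. Solvability in $K^{\mathrm{sep}}$ is decidable by the work of Ershov [Ers67]. The direct algorithm passes repeatedly to the non-smooth locus, and the standard degree bounds for such a process are doubly exponential (compare [CK97]).

The local fields of characteristic $p$ are less well understood. Equations over $\mathbb F_q[[t]]$ are decidable by an effective form of Greenberg's theorem [Gre66, BDLD79]. Over $\mathbb F_q((t))$, decidability is known under resolution of singularities [DS03], and unconditionally when $t$ does not appear in the coefficients [AF16].

### 1.2 Our results

We call the following problem the *separable Nullstellensatz*. Given polynomials in $x_1,\dots,x_n$ with coefficients in $\mathbb F_q[t_1,\dots,t_\ell]$, decide whether they have a common zero in the separable closure of $\mathbb F_q(t_1,\dots,t_\ell)$. Our main result determines its complexity.

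**Theorem 1.1** (see Theorem 5.2). *For every finite field $\mathbb F_q$, the separable Nullstellensatz is $\mathsf{PSPACE}$-complete under polynomial-time many-one reductions. Hardness holds already for $\ell=1$.*

To our knowledge, this is the first natural field over which solvability is shown to be complete for a classical complexity class believed to exceed $\mathsf{NP}$. Unless $\mathsf{CH}=\mathsf{PSPACE}$, the theorem of [AGS26] fails when the algebraic closure is replaced by the separable closure, although the two differ only by $p$-power roots.

The lower bound needs only one element that is not a $p$-th power.

**Theorem 1.2** (see Theorem 3.4). *Let $L$ be a field of characteristic $p$, let $t\in L\setminus L^p$, and let $R$ be a ring with $\mathbb F_p[t]\subseteq R\subseteq L$. Deciding whether a system over $\mathbb F_p[t]$ has a solution in $R$ is $\mathsf{PSPACE}$-hard.*

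This covers $\mathbb F_q[[t]]$ and $\mathbb F_q((t))$. The proof also applies to highly ramified $p$-adic rings (Corollary 7.2).

Finite fields are perfect, so Theorem 1.2 says nothing about them. By [AGS26], one can decide in $\mathsf{CH}$ whether a system over $\mathbb F_q$ has a solution in *some* extension $\mathbb F_{q^N}$. We show that naming the extension makes the problem harder.

**Theorem 1.3** (see Theorem 6.3). *Consider the problem of deciding, given a finite field $\mathbb F_q$, a system over $\mathbb F_q$, and $N$ in binary, whether the system has a solution in $\mathbb F_{q^N}$. If this problem is in $\mathsf{CH}$, then $\mathsf{CH}=\mathsf{PSPACE}$.*

We do not determine the complexity of the Nullstellensatz over $\overline{\mathbb F}_q$, which remains between $\mathsf{NP}$ and $\mathsf{CH}$. For local rings and prescribed finite fields, we prove lower bounds only.

### 1.3 Proof overview

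#### 1.3.1 Reading digits with equations

If $t$ is not a $p$-th power, then the equation
$$u=u_0^p+t\,u_1^p+\dots+t^{p-1}u_{p-1}^p$$
determines $u_0,\dots,u_{p-1}$ from $u$. For $u\in\mathbb F_p[t]$, it sorts the monomials of $u$ by the lowest base-$p$ digit of their exponents. These are the Cartier operators, familiar from Christol's theorem [Chr79].

We use them to permute and compare digits of exponents, and so to multiply two exponentially long coefficient vectors entry by entry. A polynomial can then store a truth table, and a short system of equations can evaluate a quantified Boolean formula. The use of exponentially long words to capture $\mathsf{PSPACE}$ goes back to work on unit-cost machines [HS74, PS76]. Over the algebraic closure the displayed equation has a positive-dimensional solution set, and the simulation breaks down.

#### 1.3.2 Certificates for separable points

For the upper bound, we show that every solution lies on a smooth variety that is locally contained in the solution set and has equations of singly exponential degree. We add these equations one at a time.

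Suppose an input polynomial $f$ vanishes to high order on the smooth variety built so far. Differentiating until the order drops to one would multiply the degree by that order, and repeating this would give doubly exponential degrees. Instead, we first take a Frobenius root of $f$, after which fewer than $p$ derivatives per variable suffice. Each new equation then costs only a polynomial factor in degree and is described by polynomially many bits. The algorithm tries every description.

Frobenius roots and their degree bound come from Blickle, Mustață, and Smith [BMS08]. The device for restricting them to a complete intersection is Fedder's [Fed83]. Alternating root extraction with Jacobian determinants parallels Kohn's algorithm and Siu's effective version of it [Siu07].

#### 1.3.3 Frobenius as a clock

Over a finite field, we choose a point $\alpha$ on which Frobenius acts as multiplication by a root of unity $\zeta$ of exponential order. One semilinear equation then encodes a product of exponentially many matrices $A(\zeta^j\alpha)$. At $\alpha=1$, such a product can simulate polynomial space [Bar89, CF91]. Frobenius fixes $1$, so we cannot use that point directly. We reach it by interpolation, which can be done in $\mathsf{CH}$.

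### 1.4 Organization

Section 2 fixes notation and collects standard tools. Section 3 proves hardness over imperfect fields. Section 4 constructs the smooth varieties used in Section 5 to prove the upper bound. Section 6 treats prescribed finite fields, and Section 7 gives applications.

## 2 Preliminaries

### 2.1 Notation and conventions

Except in Section 6, we fix a prime $p$ and a finite field $k$ of characteristic $p$. We write $K=k(t_1,\dots,t_\ell)$, let $\Omega$ be an algebraic closure of $K$, and let $K^{\mathrm{sep}}\subseteq\Omega$ be the separable closure.

Input polynomials may be given densely, sparsely, or by arithmetic circuits. Introducing one unknown per gate produces equations of total degree at most two and preserves solvability over every ring. The three representations are therefore equivalent for our purposes.

For a power $Q$ of $p$ and an ideal $\mathfrak b$, we write $\mathfrak b^{[Q]}$ for the ideal generated by the $Q$-th powers of the elements of $\mathfrak b$.

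### 2.2 Frobenius roots and separable points

Let $z=(z_1,\dots,z_\nu)$. Over a perfect field, every polynomial $F(z)$ has a unique expression
$$F=\sum_{\mu\in\{0,\dots,Q-1\}^\nu}F_\mu^{\,Q}\,z^\mu .$$
We call the $F_\mu$ the *$Q$-th Frobenius roots* of $F$. They satisfy $\deg F_\mu\le(\deg F)/Q$. If $F\in k[z]$, then its roots over $\Omega$ lie in $k[z]$, by uniqueness.

**Lemma 2.1** ([BMS08]). *For an ideal $\mathfrak b\subseteq\Omega[z]$, we have $F\in\mathfrak b^{[Q]}$ if and only if $F_\mu\in\mathfrak b$ for all $\mu$.*

*Proof.* If $F=\sum_i b_i^QB_i$ with $b_i\in\mathfrak b$, then uniqueness gives $F_\mu=\sum_i b_i(B_i)_\mu$. The converse is immediate. ∎

**Lemma 2.2.** *If a system over $K$ has a solution in a separable algebraic extension of a rational function field $K(u_1,\dots,u_s)$, then it has a solution in $K^{\mathrm{sep}}$.*

*Proof.* Write the coordinates of the solution as polynomials over $K(u)$ in a primitive element $\theta$, with monic separable minimal polynomial $\Pi$. After substitution, each equation becomes a multiple of $\Pi$. Since $K$ is infinite, we can specialize $u$ to a point of $K^s$ where no denominator vanishes and the discriminant of $\Pi$ is nonzero. Any root of the specialized $\Pi$ lies in $K^{\mathrm{sep}}$ and gives a solution. ∎

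### 2.3 Algebra in polynomial space

We use the effective Nullstellensatz in the following form.

**Theorem 2.3** ([Kol88]). *Let $P_1,\dots,P_m$ be polynomials of degree at most $E$ in $n$ variables over a field, where $E\ge3$. If they have no common zero in the algebraic closure, then $1=\sum_i H_iP_i$ for polynomials $H_i$ over that field with $\deg H_i\le E^n$.*

**Lemma 2.4.** *Let $\Lambda$ be the input length. Suppose that polynomials over $k$ in $\mathrm{poly}(\Lambda)$ variables are built from the input by $\mathrm{poly}(\Lambda)$ sums, products, partial derivatives, and Frobenius roots, with all degrees at most $2^{\mathrm{poly}(\Lambda)}$. Split the variables into parameters $u$ and unknowns. Then one can decide in space $\mathrm{poly}(\Lambda)$ whether a given subset of these polynomials has a common zero over the algebraic closure of $k(u)$.*

*Proof.* Each polynomial is a dense array of length $2^{\mathrm{poly}(\Lambda)}$, and each operation can be performed in space logarithmic in that length. We compose the operations by recomputing entries on demand. The space bounds add, so every coefficient is computable in polynomial space.

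By Theorem 2.3, the question reduces to the solvability of a linear system over $k(u)$, and hence to comparing two ranks. The matrices have size and degree $2^{\mathrm{poly}(\Lambda)}$. Let $B$ exceed the degree of every minor. Substituting $u_i\mapsto u^{B^{i}}$ preserves the ranks and keeps the degrees singly exponential.

The rank of a matrix of univariate polynomials over $k$ is computable by uniform circuits of depth polylogarithmic in its size and degree [Mul87, Ber84, BCP83]. It is therefore computable in polylogarithmic space [Bor77], which here is $\mathrm{poly}(\Lambda)$. ∎

## 3 Hardness over imperfect fields

In this section, we evaluate quantified Boolean formulas by short programs over $\mathbb F_p[t]$, and then turn these programs into equations.

**Definition 3.1.** For $0\le c<p$, the *Cartier operator* $C_c$ on $\mathbb F_p[t]$ is
$$C_c\Big(\sum_i a_it^i\Big)=\sum_i a_{pi+c}\,t^i .$$
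A *Cartier program* is a straight-line program over $\mathbb F_p[t]$ with constants $1$ and $t$ and operations $+,-,\times,C_0,\dots,C_{p-1}$.

Every $u\in\mathbb F_p[t]$ satisfies $u^p=u(t^p)$, and therefore
$$u=\sum_{c=0}^{p-1}t^c\,C_c(u)^p. \tag{1}$$

For $u=\sum_i u_it^i$ and $v=\sum_i v_it^i$, write $u\odot v=\sum_i u_iv_it^i$.

**Lemma 3.2.** *Given $\kappa\ge1$, one can construct in time $\mathrm{poly}(\kappa)$ a Cartier program that maps any $u,v$ of degree less than $p^\kappa$ to $u\odot v$.*

*Proof.* Let $M=p^\kappa$. By repeated $p$-th powering, compute
$$U=u\cdot v^M=\sum_{i,j<M}u_iv_j\,t^{i+Mj}.$$
Regard each exponent as a string of $2\kappa$ base-$p$ digits, numbered from $0$. The lower half is $i$ and the upper half is $j$. On polynomials of degree less than $p^{2\kappa}$, define the linear maps
$$\rho_c(W)=t^{\,c\,p^{2\kappa-1}}C_c(W),\qquad \rho=\sum_c\rho_c .$$
The map $\rho$ rotates the digits of each exponent by one place. The map $\rho_c$ does the same to monomials whose lowest digit is $c$, and kills the others. Hence
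$$\pi_{r,c}=\rho^{\,2\kappa-1-r}\circ\rho_c\circ\rho^{\,r}$$
fixes the monomials whose digit $r$ equals $c$ and kills the others.

It follows that $\sum_c\pi_{r,c}\circ\pi_{\kappa+r,c}$ keeps exactly the monomials in which $i$ and $j$ agree in digit $r$. Applying these maps to $U$ for $r=0,\dots,\kappa-1$ leaves $\sum_i u_iv_it^{i+Mi}$.

Finally, $\sum_cC_c$ deletes the lowest digit of each exponent. Applying it $\kappa$ times gives $u\odot v$. The program has $O(\kappa^2)$ gates. ∎

**Lemma 3.3.** *Given a closed quantified Boolean formula, one can construct in polynomial time a Cartier program whose output is $1$ if the formula is true and $0$ otherwise.*

*Proof.* Encode a function $\varphi:\{0,1\}^\kappa\to\{0,1\}$ by
$$[\varphi]=\sum_{b\in\{0,1\}^\kappa}\varphi(b)\,t^{\,b_0+b_1p+\dots+b_{\kappa-1}p^{\kappa-1}} .$$
The constant function $\mathbf 1$ and the variables have short programs:
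$$[\mathbf 1]=\prod_j\big(1+t^{p^j}\big),\qquad [b_i]=t^{p^i}\prod_{j\ne i}\big(1+t^{p^j}\big).$$
We have $[\neg\varphi]=[\mathbf 1]-[\varphi]$ and $[\varphi\wedge\psi]=[\varphi]\odot[\psi]$. By Lemma 3.2, we can therefore compute the encoding of the quantifier-free part.

Number the variables so that $b_0$ is quantified innermost. For $c\in\{0,1\}$, the polynomial $C_c[\varphi]$ encodes the restriction of $\varphi$ to $b_0=c$, with the remaining variables renumbered. Thus
$$[\forall b_0\,\varphi]=C_0[\varphi]\odot C_1[\varphi].$$
Existential quantifiers are obtained by negation. After all quantifiers are removed, the encoding is the truth value. ∎

**Theorem 3.4.** *Let $L$ be a field of characteristic $p$, let $t\in L\setminus L^p$, and let $\mathbb F_p[t]\subseteq R\subseteq L$ be a ring. Solvability in $R$ of systems over $\mathbb F_p[t]$ is $\mathsf{PSPACE}$-hard under polynomial-time many-one reductions.*

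*Proof.* The element $t$ is transcendental over $\mathbb F_p$, since every algebraic element of $L$ is a $p$-th power. Take the program of Lemma 3.3 and introduce an unknown for each gate. Each constant or arithmetic gate gives the evident equation. For a gate $C_c(u)$, introduce unknowns $u_0,\dots,u_{p-1}$, impose
$$u=\sum_{e=0}^{p-1}t^eu_e^p,$$
and identify the gate with $u_c$. By (1), the true values of the program solve these equations in $\mathbb F_p[t]$.

There is no other solution in $L$. Indeed, suppose by induction that $u$ has its true value. Then (1) gives
$$\sum_e t^e\big(u_e-C_e(u)\big)^p=0.$$
Since $t\notin L^p$, the elements $1,t,\dots,t^{p-1}$ are linearly independent over $L^p$. So $u_e=C_e(u)$ for all $e$.

Add the equation that the output equals $1$. The resulting system is solvable in $R$ exactly when the formula is true. ∎

## 4 Smooth charts of low degree

In this section, we construct a smooth variety through each solution of a system. Fix $f_1,\dots,f_m\in k[z_1,\dots,z_\nu]$ of degree at most $d$. In the application, $z$ will consist of both the parameters $t_i$ and the unknowns $x_j$.

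### 4.1 Local coordinates

**Definition 4.1.** A *chart* at $y\in\Omega^\nu$ is a list $g=(g_1,\dots,g_s)$ of polynomials in $k[z]$ that vanish at $y$ and have linearly independent differentials there. The empty list is allowed.

Given a chart, choose $I\subseteq\{1,\dots,\nu\}$ of size $s$ such that
$$J=\det(\partial g_i/\partial z_j)_{j\in I}$$
is nonzero at $y$. Put $w_j=z_j-y_j$ for $j\notin I$, and let $\mathfrak m\subset\Omega[z]$ be the maximal ideal of $y$. The completed local ring at $y$ is
$$\widehat{\mathcal O}=\Omega[[g_1,\dots,g_s,w]].$$
We write $\bar h$ for the image of a polynomial $h$ in $\widehat{\mathcal O}/(g)=\Omega[[w]]$, and $\mathfrak n$ for the maximal ideal of $\Omega[[w]]$. We also set
$$G=g_1\cdots g_s,\qquad S=\sum_i\deg g_i .$$

For $j\notin I$, let $\delta_jh$ be the Jacobian determinant of $(g_1,\dots,g_s,h)$ with respect to the variables in $I$ followed by $z_j$. This derivation kills every $g_i$, sends $w_j$ to $J$, and kills the other $w_{j'}$. Therefore
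$$\overline{\delta_jh}=\bar J\,\frac{\partial\bar h}{\partial w_j},\qquad \deg\delta_jh\le\deg h+S. \tag{2}$$

The next lemma says that Frobenius roots on the chart can be computed in the ambient polynomial ring.

**Lemma 4.2.** *Let $P$ and $Q$ be powers of $p$, let $f\in k[z]$, and let $F_\mu$ be the $Q$-th Frobenius roots of $F=G^{Q-1}f$. Then $\bar f\in\mathfrak n^{[PQ]}$ if and only if $\bar F_\mu\in\mathfrak n^{[P]}$ for all $\mu$.*

*Proof.* Let $\mathfrak b=(g)+\mathfrak m^{[P]}\subseteq\Omega[z]$. Both $\mathfrak b$ and $\mathfrak b^{[Q]}$ are $\mathfrak m$-primary, so membership in them can be tested in $\widehat{\mathcal O}$. There they generate the ideals $(g_i,w_j^P)_{i,j}$ and $(g_i^Q,w_j^{PQ})_{i,j}$, respectively.

Thus $\bar F_\mu\in\mathfrak n^{[P]}$ means that $F_\mu\in\mathfrak b$. By Lemma 2.1, this holds for all $\mu$ exactly when
$$(g_1\cdots g_s)^{Q-1}f\in(g_i^Q,w_j^{PQ})_{i,j}.$$
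The $g_i$ and $w_j$ are the variables of the power series ring $\widehat{\mathcal O}$. Comparing monomials, the last condition is equivalent to $f\in(g_i,w_j^{PQ})_{i,j}$, that is, to $\bar f\in\mathfrak n^{[PQ]}$. ∎

**Lemma 4.3.** *Suppose $\bar h\in\mathfrak n\setminus\mathfrak n^{[p]}$. Then applying fewer than $\nu p$ suitably chosen operators $\delta_j$ to $h$ gives a polynomial $h'$ such that $(g_1,\dots,g_s,h')$ is a chart at $y$.*

*Proof.* Call a monomial in $w$ *reduced* if all its exponents are less than $p$. Let $\lambda(h)$ be the least degree of a reduced monomial occurring in $\bar h$. This is the order of $\bar h$ in $\Omega[[w]]/\mathfrak n^{[p]}$, so multiplication by a unit does not change it. By hypothesis, $1\le\lambda(h)\le\nu(p-1)$.

Choose a variable $w_j$ in a reduced monomial of $\bar h$ of least degree. Its exponent is nonzero modulo $p$, so that monomial survives differentiation by $w_j$. Moreover, every reduced monomial of $\partial\bar h/\partial w_j$ comes from a reduced monomial of $\bar h$. Since $\bar J$ is a unit, (2) gives $\lambda(\delta_jh)=\lambda(h)-1$.

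After $\lambda(h)-1$ such steps, we obtain $h'$ with $\lambda(h')=1$. Then $\bar h'$ has zero constant term and nonzero linear part. So $h'(y)=0$, and the differential of $h'$ at $y$ is independent of those of the $g_i$. ∎

### 4.2 Recipes

We now list the choices needed to build a chart, without reference to the point $y$. Put
$$D=d(\nu p+1)^\nu .$$

**Definition 4.4.** A *step* extends a list $g_1,\dots,g_s$ with $s<\nu$. It chooses

- an index $i\le m$ and a set $I\subseteq\{1,\dots,\nu\}$ of size $s$;
- a power $Q$ of $p$ with $1\le Q\le dD^\nu$, and an exponent $\mu\in\{0,\dots,Q-1\}^\nu$;
- indices $j_1,\dots,j_\lambda\notin I$, where $0\le\lambda<\nu p$.

It then appends
$$g_{s+1}=\delta_{j_\lambda}\cdots\delta_{j_1}\big((G^{Q-1}f_i)_\mu\big).$$
A *recipe* is a sequence of at most $\nu$ steps, starting from the empty list.

A recipe is described by $\mathrm{poly}(\nu,\log d,\log m)$ bits. The Frobenius root in a step has degree at most $S+d$, so (2) gives $\deg g_{s+1}\le\nu pS+d$. Each step thus replaces $S$ by at most $(\nu p+1)S+d$. By induction, every recipe produces a list whose degrees sum to at most $D$.

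**Proposition 4.5.** *Let $y\in\Omega^\nu$ be a common zero of $f_1,\dots,f_m$. Some recipe produces a chart $g$ at $y$ such that every $f_i$ lies in the ideal generated by $g$ in the local ring at $y$.*

*Proof.* Start with the empty chart. Suppose the current chart has $\bar f\ne0$ for some $f=f_i$. Since $\bar f\in\mathfrak n$, we have $s<\nu$. Let $Q$ be the largest power of $p$ with $\bar f\in\mathfrak n^{[Q]}$.

We first check that $Q$ is in the permitted range. Let $o$ be the order of $\bar f$, so that $Q\le o$. On a general line through the origin of $w$-space, $\bar f$ has order exactly $o$. Hence $y$ is an isolated solution of multiplicity $o$ of the system consisting of $g$, $f$, and $\nu-s-1$ linear equations. Bézout's inequality [Ful98, Example 12.3.1] gives
$$o\le d\prod_i\deg g_i\le dD^\nu.$$

Now apply Lemma 4.2 twice. With $P=1$, it shows that every root $(G^{Q-1}f)_\mu$ has its image in $\mathfrak n$. With $P=p$, the maximality of $Q$ shows that some root has its image outside $\mathfrak n^{[p]}$. Applying Lemma 4.3 to that root gives a step that produces a longer chart at $y$.

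A chart has length at most $\nu$, so the process ends with $\bar f_i=0$ for all $i$. Thus $f_i\in(g)\widehat{\mathcal O}$. Completion is faithfully flat, so $f_i$ lies in $(g)$ in the local ring itself. ∎

## 5 Deciding the separable Nullstellensatz in polynomial space

In this section, we reduce the separable Nullstellensatz to exponentially many instances of the ordinary Nullstellensatz, each of singly exponential degree.

Let $f_1,\dots,f_m\in k[t_1,\dots,t_\ell,x_1,\dots,x_n]$. We use Section 4 with $z=(t,x)$ and $\nu=\ell+n$. For a list $g=(g_1,\dots,g_r)$ and a set $X$ of $r$ of the unknowns $x_j$, let $\Delta$ be the Jacobian determinant of $g$ with respect to $X$. Let $K'$ be the field obtained from $K$ by adjoining the remaining $x_j$ as indeterminates. Consider the system
$$f_1=\dots=f_m=0,\qquad g_1=\dots=g_r=0,\qquad v\Delta=1 \tag{3}$$
over $K'$, in the unknowns $X$ and $v$.

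**Lemma 5.1.** *The $f_i$ have a common zero in $(K^{\mathrm{sep}})^n$ if and only if, for some list $g$ produced by a recipe and some $X$, system (3) has a solution in the algebraic closure of $K'$.*

*Proof.* Suppose (3) has a solution. Its $X$-coordinates solve the square system $g=0$ with nonzero Jacobian determinant, so they are separable algebraic over $K'$. By Lemma 2.2, the $f_i$ have a common zero over $K^{\mathrm{sep}}$.

Conversely, let $a\in(K^{\mathrm{sep}})^n$ be a common zero. Apply Proposition 4.5 at $y=(t_1,\dots,t_\ell,a)\in\Omega^\nu$ to obtain $g=(g_1,\dots,g_r)$. Each derivation $\partial/\partial t_i$ of $K$ extends to $K^{\mathrm{sep}}$. Differentiating the identity $g(t,a)=0$ gives
$$\frac{\partial g}{\partial t_i}(y)=-\sum_{j=1}^n\frac{\partial g}{\partial x_j}(y)\,\frac{\partial a_j}{\partial t_i}.$$
So the $t$-columns of the Jacobian matrix at $y$ lie in the span of the $x$-columns. The full matrix has rank $r$, and hence some choice of $X$ has $\Delta(y)\ne0$.

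Now regard the $t_i$ as elements of $\Omega$, and let
$$W=\{x\in\Omega^n: g(x)=0,\ \Delta(x)\ne0\}.$$
Projection from $W$ to the $n-r$ coordinates outside $X$ is étale, and therefore open. By Proposition 4.5, the $f_i$ vanish on a Zariski neighbourhood of $a$ in $W$. The image of this neighbourhood is dense in $\Omega^{n-r}$.

If (3) had no solution, then $1$ would lie in the ideal generated by its equations over $K'$. Clearing denominators would give a nonzero polynomial in the coordinates outside $X$ that vanishes on this dense image. This is impossible. ∎

**Theorem 5.2.** *The separable Nullstellensatz over $k$ is $\mathsf{PSPACE}$-complete. The upper bound holds with $\ell$ as part of the input, and the lower bound holds for every fixed $\ell\ge1$.*

*Proof.* The element $t_1$ is not a $p$-th power in $K^{\mathrm{sep}}$, so hardness follows from Theorem 3.4.

For the upper bound, we may assume $d=2$. Enumerate all recipes and all sets $X$. Each has a description of polynomial length.

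For a fixed recipe, the power $G^{Q-1}$ takes polynomially many multiplications by repeated squaring. Each Jacobian determinant takes polynomially many derivatives and ring operations [Ber84]. So the polynomials in (3) are built by polynomially many of the operations in Lemma 2.4, and all intermediate degrees are singly exponential.

By Lemma 2.4, we can test (3) in polynomial space. We accept if any test succeeds, which is correct by Lemma 5.1. ∎

## 6 Solutions in a prescribed finite field

In this section, the characteristic is part of the input. Let $\mathrm{FHN}$ be the following problem. We are given a finite field $\mathbb F_q$, specified by a prime and an irreducible polynomial, a system over $\mathbb F_q$, and $N$ in binary. We must decide whether the system has a solution in $\mathbb F_{q^N}$.

We use the scaled-up form of Barrington's theorem.

**Theorem 6.1** ([Bar89, CF91]). *For every language $\mathcal L\in\mathsf{PSPACE}$, there are a polynomial $n$ and a polynomial-time map $(w,j)\mapsto\sigma_j\in S_5$, defined for $0\le j<2^{n(|w|)}$, such that $w\in\mathcal L$ exactly when the ordered product $\sigma_0\sigma_1\cdots$ is not the identity.*

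The following lemma lets equations over a large field certify the trace of a long matrix product.

**Lemma 6.2.** *Let $E/F$ be a cyclic extension of degree $N$, with generator $\tau$ and norm $\mathrm{Nm}$. Let $\Phi$ be a $\tau$-semilinear map on $E^r$, so that $\Phi^N$ is linear, and let $c_1,\dots,c_r\in E$. Then $\Phi^N$ has characteristic polynomial $\prod_i(Z-\mathrm{Nm}(c_i))$ if and only if $\Phi$ is upper triangular with diagonal $c_1,\dots,c_r$ in some basis.*

*Proof.* If $\Phi$ has matrix $U$, then $\Phi^N$ has matrix $U\,\tau(U)\cdots\tau^{N-1}(U)$. This proves the "if" direction.

For the converse, we find a nonzero $v$ with $\Phi v=c_1v$. If $c_1=0$, then $\Phi^N$ is singular, so $\Phi$ has a nonzero kernel. Otherwise, the space $\ker(\Phi^N-\mathrm{Nm}(c_1))$ is nonzero and $\Phi$-stable. On it, the semilinear map $c_1^{-1}\Phi$ has $N$-th power equal to the identity. By Galois descent, this map has a nonzero fixed vector $v$.

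In both cases $\Phi^Nv=\mathrm{Nm}(c_1)v$. We conclude by induction on the quotient by $Ev$. ∎

**Theorem 6.3.** *If $\mathrm{FHN}\in\mathsf{CH}$, then $\mathsf{CH}=\mathsf{PSPACE}$.*

*Proof.* Let $\mathcal L\in\mathsf{PSPACE}$ and fix an input $w$. Pad the sequence of Theorem 6.1 with identities to length $N=7^n$, and let $P_j$ be the permutation matrix of $\sigma_j$. We must decide whether $P_0\cdots P_{N-1}$ has trace $5$.

*The matrix polynomial.* Let $p\equiv1\pmod N$ be a prime, to be specified below. Let $\eta\in\mathbb F_p$ have order $N$, and put $\zeta=\eta^{60}$, which also has order $N$. We construct an arithmetic circuit for a $5\times5$ matrix $A(x)$ over $\mathbb F_p[x]$ with $A(\zeta^j)=P_j$ for all $j$.

Write $j=\sum_i j_i7^i$ and start from $x_0=x=\zeta^j$. Inductively, let $x_i$ be $\zeta^j$ with the digits below position $i$ removed from the exponent. Then
$$x_i^{N/7^{i+1}}=(\zeta^{N/7})^{j_i}.$$
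Polynomials of degree at most six in this quantity give the bits of $j_i$ and the factor $\zeta^{-j_i7^i}$. Multiplying $x_i$ by that factor gives $x_{i+1}$. We feed the resulting bits into an arithmetized Boolean circuit for $P_j$.

The number $s$ of gates is polynomial in $|w|$ and does not depend on $p$. In particular, $\deg A\le2^s$. Now take $p\equiv1\pmod{7^{n+s+1}}$. By Linnik's theorem [Lin44], there is such a prime with polynomially many bits. Put $q=p^{60}$. With an $\mathsf{NP}$ oracle, we can find $p$, $\eta$, and a presentation of $\mathbb F_q$.

*The trace polynomial.* Define
$$B(x)=A(x)A(\zeta x)\cdots A(\zeta^{N-1}x).$$
Replacing $x$ by $\zeta x$ shifts the factors cyclically and so preserves the characteristic polynomial. Its coefficients therefore lie in $\mathbb F_p[x^N]$. In particular, $\operatorname{tr}B(x)=T(x^N)$ for a polynomial $T$ of degree at most $2^s$. Since $p>5$, the value $T(1)\in\mathbb F_p$ decides whether $w\in\mathcal L$.

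*Evaluating $T$ with the oracle.* Let $h=(p-1)/N$, so that $h>2^s$. The set
$$\mathcal A=\{a\in\mathbb F_p:a^h=\eta\}$$
has $h$ elements. Fix $a\in\mathcal A$ and any $\alpha$ with $\alpha^N=a$. Then $\alpha^p=\eta\alpha$, so $\alpha^q=\zeta\alpha$ and $\mathbb F_q(\alpha)=\mathbb F_{q^N}$.

Let $\tau$ be the $q$-th power map, and define $\Phi(v)=A(\alpha)\tau(v)$ on $\mathbb F_{q^N}^{\,5}$. Then $\Phi^N=B(\alpha)$. Its characteristic polynomial has degree five and coefficients in $\mathbb F_p$, so it splits over $\mathbb F_q$.

Since $N$ is odd, $\mathrm{Nm}(\alpha)=a$. Since $a^{(q-1)/N}=\zeta$, the element $a$ generates $\mathbb F_q^\times$ modulo $N$-th powers. Every element of $\mathbb F_q$ is therefore of the form
$$\mathrm{Nm}(b\alpha^e)=b^Na^e,\qquad b\in\mathbb F_q,\quad 0\le e<N.$$

Guess five pairs $(b_i,e_i)$. Consider the following system in an unknown $\alpha$, unknown matrices $Y$ and $Y'$, and an unknown upper triangular matrix $U$:
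$$\alpha^N=a,\qquad YY'=\mathrm{Id},\qquad A(\alpha)\,\tau(Y)=YU,\qquad U_{ii}=b_i\alpha^{e_i}.$$
By repeated squaring, it has polynomial size. By Lemma 6.2, it is solvable in $\mathbb F_{q^N}$ for some guess, and every successful guess satisfies
$$T(a)=\sum_{i=1}^5 b_i^Na^{e_i}.$$
Thus $T(a)$ is computable in polynomial time with an $\mathsf{NP}^{\mathrm{FHN}}$ oracle.

*Interpolation.* The set $\mathcal A$ consists of the roots of $Z^h-\eta$, and $\deg T<h$. Lagrange's formula gives
$$T(1)=\sum_{a\in\mathcal A}T(a)\,\frac{1-\eta}{(1-a)\,h\,a^{h-1}} .$$
Represent each term by an integer between $0$ and $p-1$. Their sum is a $\#\mathsf P$ function relative to $\mathsf{NP}^{\mathrm{FHN}}$. If $\mathrm{FHN}\in\mathsf{CH}$, it follows that $\mathcal L\in\mathsf{CH}$. The inclusion $\mathsf{CH}\subseteq\mathsf{PSPACE}$ is standard. ∎

## 7 Applications

In this section, we record three consequences of Sections 3 and 5. The first concerns Hilbert's tenth problem over local fields.

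**Corollary 7.1.** *For every finite field $\mathbb F_q$, solvability of systems over $\mathbb F_q[t]$ is $\mathsf{PSPACE}$-hard both in $\mathbb F_q[[t]]$ and in $\mathbb F_q((t))$.*

*Proof.* The element $t$ is not a $p$-th power in $\mathbb F_q((t))$. Apply Theorem 3.4. ∎

The second transfers hardness to characteristic zero, using the fact that a highly ramified $p$-adic ring resembles $\mathbb F_p[[t]]$ modulo $p$.

**Corollary 7.2.** *Fix a prime $p$. Given $e$ in unary and a system over $\mathbb Z$, deciding whether the system has a solution in $\mathcal O_e=\mathbb Z_p[p^{1/p^e}]$ is $\mathsf{PSPACE}$-hard.*

*Proof.* Take the system of Theorem 3.4, and let $e$ be the number of gates in its program. Treat $t$ as an unknown subject to $t^{p^e}=p$. Lift every other equation $P=0$ to the integers, and replace it by $P=p\,v_P$ with a new unknown $v_P$.

Any permitted value of $t$ is a uniformizer and identifies $\mathcal O_e/p\mathcal O_e$ with $\mathbb F_p[t]/(t^{p^e})$. So the new system is solvable in $\mathcal O_e$ exactly when the original system is solvable modulo $t^{p^e}$. This is the case when the formula is true.

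Conversely, take a solution modulo $t^{p^e}$. We claim that gate $i$ agrees with its true value modulo $t^{p^{e-i}}$. Arithmetic gates lose no precision. For a Cartier gate, a congruence
$$\sum_c t^cu_c^p\equiv u\pmod{t^{pM}}$$
forces $u_c\equiv C_c(u)\pmod{t^M}$, by comparing coefficients. The claim follows by induction. The true output is then congruent to $1$ modulo $t$, so the formula is true. ∎

The last application extends Theorem 5.2 to arbitrary existential sentences and arbitrary separably closed fields.

**Corollary 7.3.** *Let $L$ be a separably closed field of characteristic $p$, and let $t_1,\dots,t_\ell\in L$ be $p$-independent, with $\ell\ge1$. The existential theory of $L$, in the language of rings with constants $t_1,\dots,t_\ell$, is $\mathsf{PSPACE}$-complete.*

*Proof.* Hardness is Theorem 3.4. For the upper bound, enumerate the truth assignments to the atoms that satisfy the Boolean part of the sentence. Replace each inequation $P\ne0$ by $vP=1$. It remains to test a system of equations.

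By Mac Lane's criterion, $p$-independence implies that $L$ is separable over $K=\mathbb F_p(t_1,\dots,t_\ell)$. Any solution in $L$ thus lies in a separably generated extension of $K$. By Lemma 2.2, the system is solvable in $L$ exactly when it is solvable in $K^{\mathrm{sep}}\subseteq L$. Apply Theorem 5.2. ∎
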